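\documentclass[reqno,a4paper,11pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}
\usepackage[colorlinks=true]{hyperref}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\pr}{pr}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\DD}{\mathscr{D}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\mmax}{\mu_{\max}}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem*{MainTheorem}{Main Theorem}
\newtheorem*{Claim}{Claim}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\setenumerate{label={\textup{(\alph*)}}}

\title[Big stratified bundles and general type]{Big stratified bundles and varieties of general type in positive characteristic}
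\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
A complex projective variety is of general type if its fundamental group has a big, Zariski dense representation in a semisimple group. We prove an analogue for varieties in characteristic $p>0$, for all $p$ and in all dimensions: a normal projective variety which carries a big stratified bundle with semisimple monodromy has big canonical divisor. The same holds for representations of the \'etale fundamental group over local fields of characteristic $p$.
\end{abstract}
\maketitle

\section{Introduction}

Let $X$ be a smooth complex projective variety, and let $\rho$ be a Zariski dense representation of $\pi_1(X)$ in a semisimple group. Assume that $\rho$ is \emph{big}, which means that it has infinite image on every curve through a very general point. Then $X$ is of general type. This theorem goes back to Mok and Zuo (\cite{Mok}, \cite{Zuo}) and to Campana, Claudon and Eyssidieux (\cite{CCE}); see \cite{Deng} for later developments. Its proofs rest on harmonic maps. Here we prove the corresponding statement for varieties in characteristic $p>0$, where stratified bundles take the place of flat bundles.

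Two lines of work in positive characteristic are closest to ours.
\begin{itemize}
\item Esnault and Mehta (\cite{EM}) proved that a smooth projective variety with a nontrivial stratified bundle is not simply connected, and Langer and Zhang (\cite{LZ}) extended this to normal varieties. We borrow from \cite{EM} the idea of treating Frobenius pullback as a dynamical system on a moduli space.
\item Langer (\cite{Lan15}) proved that a smooth, non-uniruled projective variety with $K_X\equiv 0$ has strongly semistable tangent bundle if $p$ is large. Baudin, Patakfalvi and Zhang (\cite{BPZ}) showed that $F$-isocrystals have constant slopes if $\mmax(\Omega^1_X)\leq 0$ for some ample polarization.
\end{itemize}
To reach general type one has to treat all varieties whose canonical divisor is not big, and then no such ample polarization is available.

Throughout, $k$ is an uncountable algebraically closed field of characteristic $p>0$. Over a countable field, our hypotheses are to be read after base change to such a $k$.

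\begin{MainTheorem}[see Corollaries \ref{cor:strat}, \ref{cor:rep} and \ref{cor:sub}]
Let $X$ be a normal projective $k$-variety which satisfies one of the following conditions.
\begin{enumerate}[label={\textup{(\roman*)}}]
\item $X$ carries a big stratified bundle with semisimple monodromy (Definition \ref{def:strat}).
\item The \'etale fundamental group of $X$ has a big continuous representation with semisimple monodromy over a local field of characteristic $p$.
\end{enumerate}
Then $K_X$ is big. More generally, $K_{X'}$ is big for every normal projective variety $X'$ which is generically finite over a subvariety of $X$ passing through a very general point.
\end{MainTheorem}

In particular, the conclusion holds for all normal projective birational models of $X$ and for all of its inseparable covers. We deduce it from a more precise result, Theorem \ref{thm:fibration}: if $X$ is not uniruled and $K_X$ is not big, there is a single rational fibration of $X$ along which all stratified bundles with semisimple monodromy become finite. Neither bigness nor semisimplicity can be omitted (Remark \ref{rem:sharp}). We use neither resolution of singularities nor liftings to characteristic $0$.

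The proof runs as follows. If $K_X$ is not big, there is a real valued notion of degree on $X$ for which $K_X$ has degree zero, and Frobenius preserves the resulting semistability. The Frobenius descents of a stratified bundle move in an algebraic family, to which this degree attaches a height. When the monodromy is semisimple, either the family is generated by sheaves built from the tangent bundle, or its height is divisible by every power of $p$ in a finitely generated group. In both cases the height vanishes, and this produces the fibration. The degree need not be rational, so Langton's algorithm and openness of semistability are not available for it. We replace them by arguments which use Frobenius.

Section \ref{sec:strat} collects facts about stratified bundles. Section \ref{sec:deg} treats degree functions and the canonical divisor, and Section \ref{sec:models} treats heights. The central rigidity statement is proved in Section \ref{sec:rigid}, and the Main Theorem is deduced in Section \ref{sec:main}.

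\section{Stratified bundles on normal varieties}\label{sec:strat}

Varieties are integral, and $F$ denotes the absolute Frobenius. A point is \emph{very general} if it lies outside a suitable countable union of proper closed subsets.

\begin{Definition}\label{def:strat}
Let $X$ be a normal $k$-variety.
\begin{enumerate}
\item A \emph{stratified bundle} $E$ on $X$ is a sequence of vector bundles $(E_n)_{n\geq0}$ with isomorphisms $F^*E_{n+1}\cong E_n$. For smooth $X$ this is the same as a $\DD_{X/k}$-module structure on $E_0$ (\cite[Thm.~1.3]{Gie}).
\item After the choice of a base point, $E$ spans a neutral Tannakian category. Its group $G$ is the \emph{monodromy group} of $E$. We write $E(V)$ for the stratified bundle attached to a representation $V$ of $G$. We say that $E$ has \emph{semisimple monodromy} if $G^\circ$ is semisimple.
\item If $X$ is projective, $E$ is \emph{big} if $f^*E$ has infinite monodromy for every nonconstant map $f:C\to X$ from a smooth projective curve whose image contains a very general point.
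\end{enumerate}
We use the same terms for a representation of $\pi_1^{\text{\'et}}(X)$, whose monodromy group is the Zariski closure of its image.
\end{Definition}

\begin{Proposition}\label{prop:facts}
Let $E$ be a stratified bundle of rank $r$ on a normal variety $X$, with monodromy group $G$.
\begin{enumerate}
\item The group $G$ is smooth, and it does not change when $E$ is restricted to a dense open subset. The pullback of $E$ along a dominant, generically finite map of normal varieties has monodromy group of finite index in $G$. On a suitable finite \'etale cover the monodromy group is $G^\circ$.
\item Let $X$ be projective, with ample divisor $H$. Then the $E_n$ form a bounded family and have the Hilbert polynomial of $\OO_X^r$. If $E$ is simple, $E_n$ is slope $H$-stable for $n\gg0$. If $V^G=0$, then $H^0(X,E(V)_n)=0$ for $n\gg0$.
\end{enumerate}
\end{Proposition}
\begin{proof}
Invariance under restriction is the main theorem of \cite{LZ}, and smoothness then follows from \cite[Cor.~12]{dS}. Over a dense open subset, a generically finite map is composed of a finite \'etale map and a finite universal homeomorphism. The former replaces $G$ by a subgroup of finite index and the latter leaves it unchanged. The \'etale cover is the $G/G^\circ$-torsor attached to $E$.

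The first two assertions of (b) are \cite[Cor.~2.2, Prop.~2.3]{EM} and \cite[\S7]{LZ}, together with Langer's theorem that torsion-free sheaves with fixed Hilbert polynomial and bounded maximal slope form a bounded family (\cite[Thm.~4.4]{Lan04a}). Finally, the injective $p$-linear maps $H^0(E(V)_{n+1})\to H^0(E(V)_n)$ are bijective for $n\gg 0$. A nonzero section for such an $n$ therefore gives an invariant vector.
\end{proof}

\begin{Remark}\label{rem:ultra}
We take limits of sequences of sheaves by means of ultraproducts. Fix a nonprincipal ultrafilter on $\mathbb N$, and say that a property holds for \emph{most} $n$ if it holds on a set of the ultrafilter. The ultrapower $k^*$ of $k$ is algebraically closed. If $R\subseteq k^*$ is a finitely generated $k$-subalgebra, the inclusion is represented by a sequence of $k$-points $z_n$ of $\Spec R$. Every dense open subset of $\Spec R$ contains $z_n$ for most $n$.

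A bounded sequence of sheaves $A_n$ on a projective variety $X$ is a sequence of points of a Quot scheme, so it defines a sheaf $[A_n]$ on $X_{k^*}$. This construction is compatible with morphisms, exact sequences, tensor products, $F^*$ and $H^0$. Conversely, a finite diagram of coherent sheaves on $X_{k^*}$ is defined over some $R$ and can be specialized at the $z_n$. The specialization of $[A_n]$ is $A_n$ for most $n$.
\end{Remark}

\section{Degree functions and the canonical divisor}\label{sec:deg}

From now on $X$ is a normal projective variety of dimension $d\geq1$, with smooth locus $U$ and a very ample divisor $H$. We write $\Omega=\Omega^1_U$. A Weil divisor $D$ is \emph{big} if $mD-H$ is linearly equivalent to an effective divisor for some $m>0$.

\begin{Definition}
A \emph{degree function} on $X$ is a homomorphism $\deg:\Cl(X)\to\mathbb R$ which is nonnegative on effective divisors and positive on $H$. It defines the degree of a coherent sheaf on $U$, and hence the slope $\mu$, the maximal slope $\mmax$ and \emph{semistability} of a torsion-free sheaf on $U$ or $X$. The usual notions with respect to $H$ are called $\mmax^H$ and $H$-(semi)stability.
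\end{Definition}

A degree function vanishes on algebraically trivial divisors. Indeed, let $(D_b)$ be a family of effective divisors over a smooth projective curve of genus $g$. By Riemann--Roch, every integer multiple of $D_b-D_{b_0}$ is linearly equivalent to some $D_{b_1}+\dots+D_{b_g}-gD_{b_0}$, so its degree is at least $-g\deg D_{b_0}$. By the theorem of the base (\cite{LN}), it follows that
\[\Gamma:=\deg(\Cl(X))\subseteq\mathbb R\quad\text{is a finitely generated group.}\]
It also follows that degrees are constant in flat families. By specialization, $\deg$ extends to $X_{k'}$ for every algebraically closed field $k'\supseteq k$, with the same group $\Gamma$, and $\mmax$ is invariant under such extensions. For a sheaf over any other field, slopes are computed over an algebraic closure. Note that $\mmax$ is bounded on a bounded family of torsion-free sheaves, as these embed in a fixed $\OO(aH)^b$.

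\begin{Lemma}\label{lem:HB}
If $K_X$ is not big, there is a degree function with $\deg K_X\leq 0$.
\end{Lemma}
\begin{proof}
For $D\in\Cl(X)\otimes\mathbb R$, let $\nu(D)$ be the infimum of all $t$ such that $tH-D$ lies in the cone spanned by the effective divisors. The function $\nu$ is finite and sublinear, $\nu(\pm H)=\pm1$, and $\nu(-D)\leq0$ for effective $D$. By assumption $\nu(-K_X)\geq0$. The Hahn--Banach theorem gives a linear form $\deg\leq\nu$ which agrees with $\nu$ at $-K_X$.
\end{proof}

A sheaf is \emph{strongly semistable} if all of its Frobenius pullbacks are semistable. For ample polarizations the next lemma is \cite[Thm.~2.7]{Lan04a} and \cite[Thm.~3.23]{RR}; compare \cite[\S5]{JLR} for nef classes on normal varieties. We recall why it holds for every degree function.

\begin{Lemma}\label{lem:HN}
Let $A,A'$ be torsion-free sheaves on $U$.
\begin{enumerate}
\item $A$ has a Harder--Narasimhan filtration. For $n\gg0$, the Harder--Narasimhan factors of $F^{n*}A$ are strongly semistable.
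\item If $A$ and $A'$ are strongly semistable, so is $A\otimes A'$ modulo torsion.
\end{enumerate}
\end{Lemma}
\begin{proof}
Over the perfect closure of $k(X)$, a subspace of the generic fiber of $A$ comes from a saturated subsheaf $S\subseteq F^{n*}A$ for some $n$. Give it the degree $p^{-n}\deg S$. These degrees are bounded above and satisfy $\deg(S+S')+\deg(S\cap S')\geq\deg S+\deg S'$. These two properties imply that the maximal slope is attained and that Harder--Narasimhan filtrations exist (\cite[\S2]{GKP}). This applies both to $k(X)$ and to its perfect closure, which gives (a).

For (b), let $S\subseteq A\otimes A'$, and consider its generic Pl\"ucker vector under $\SL(A)\times\SL(A')$. After a Frobenius pullback, its instability flags $(A_i)$ and $(A'_j)$ are defined over $k(X)$; they are trivial if the vector is semistable. By \cite[Prop.~1.12]{RR}, a semi-invariant for the stabilizer of these flags does not vanish on it. This gives a nonzero map between sheaves of rank one. As effective divisors have nonnegative degree, that map yields
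\[\mu(S)\leq\mu(A)+\mu(A')+\sum c_i\big(\mu(A_i)-\mu(A)\big)+\sum c'_j\big(\mu(A'_j)-\mu(A')\big)\]
with $c_i,c'_j\geq0$. Both sums are at most zero.
\end{proof}

For smooth $X$, the following is the theorem of Miyaoka--Mori combined with that of Boucksom--Demailly--P\u aun--Peternell. We need it for singular varieties, where N\'eron's smoothening process can replace resolution of singularities.

\begin{Proposition}\label{prop:psef}
If $X$ is not uniruled, then $\deg K_X\geq0$ for every degree function.
\end{Proposition}
\begin{proof}
Let $\pi:\widetilde X\to X$ be the normalized blow-up of the $d$-th Fitting ideal of $\Omega^1_X$, and let $\OO(-D)$ be the inverse image of this ideal. Then $\pi$ is an isomorphism over $U$, and $Q:=\pi^*\Omega^1_X/\text{torsion}$ is locally free. The Cartier divisor $L=c_1(Q)+d\cdot D$ satisfies $\pi_*L=K_X$.

Assume $\deg K_X<0$. Then $L$ is not pseudo-effective. The pseudo-effective cone is dual to the cone of movable curves (\cite[Thm.~2.22]{FL}). So there is a smooth projective curve $C\to\widetilde X$, of genus $g$ say, with $L\cdot C<0$, such that some $c\in C$ maps to a very general point of $X$.

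View $f:C\to X$ as a section of $X\times C\to C$. The torsion of $f^*\Omega^1_X$ has length $D\cdot C$. Dilate $X\times C$ at a point of the section where there is torsion. This lowers the length of the torsion by at least one (\cite[3.3, Prop.~5]{BLR}). It raises the degree of the conormal sheaf modulo torsion by exactly $d$, because local coordinates vanishing on the section are all divided by a uniformizer. After at most $D\cdot C$ steps the section lies in the smooth locus over $C$ (\cite[3.3, Lem.~1]{BLR}), and its normal bundle has degree at least $-L\cdot C$. By \cite[II.1.7]{Kol}, the deformations of $f$ which fix $f(c)$ therefore have dimension at least $-L\cdot C-dg$.

Composing $f$ with the $n$-th power of the Frobenius of $C$ multiplies $L\cdot C$ by $p^n$ and does not change $g$. So we may assume that this dimension is positive. Mori's bend and break (\cite[Prop.~3.1]{Deb}) then gives a rational curve through $f(c)$, and $X$ is uniruled.
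\end{proof}

We will work under the hypothesis
\begin{equation}\label{eq:hyp}
X\text{ is not uniruled, and }\deg\text{ is a degree function with }\deg K_X=0.\tag{$*$}
\end{equation}
It is stable under extension of the algebraically closed base field. The next result is proved by the method of foliations of Miyaoka and Ekedahl. For ample polarizations, (a) and (b) go back to \cite{Lan15} when $p$ is large. It is observed in \cite[Rem.~1.7]{BPZ}, using an argument of Jovinelly, Lehmann and Riedl, that the bound on $p$ can be removed if resolutions exist.

\begin{Proposition}\label{prop:ss}
Assume \eqref{eq:hyp}, and let $A$ be a torsion-free sheaf on $U$.
\begin{enumerate}
\item If $A$ is semistable, it is strongly semistable. Hence $\mmax(F^*A)=p\,\mmax(A)$ for all $A$.
\item $\Omega$ is semistable of degree $0$.
\item We have $p\,\mmax(F_*A)\leq\mmax(A)$ and $p\,\mmax^H(F_*A)\leq\mmax^H(A)+c_0$, where $c_0$ depends only on $X$ and $H$.
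\item If $E$ is a stratified bundle, every $E_n$ is semistable of degree $0$.
\end{enumerate}
\end{Proposition}
\begin{proof}
Let $\mathcal F\subseteq T_U$ be a foliation, that is, a saturated subsheaf closed under brackets and $p$-th powers. The quotient $\psi:X\to X/\mathcal F$ is a finite universal homeomorphism onto a normal projective variety, and $\psi^*K_{X/\mathcal F}=K_X-(p-1)c_1(\mathcal F)$ (\cite[Cor.~3.4]{Eke}). Proposition \ref{prop:psef}, applied to the degree function $\deg\circ\,\psi^*$, gives
\begin{equation}\label{eq:fol}\deg\mathcal F\leq0.\end{equation}

(a) Suppose not. By Lemma \ref{lem:HN}, there is a proper saturated subsheaf $0\neq S\subseteq F^{n*}A$ such that all slopes of $F^{m*}S$ exceed all slopes of $F^{m*}(F^{n*}A/S)$, for every $m\geq 0$. Take $n$ minimal. Then $n\geq1$, and by Cartier descent $S$ is not stable under the canonical connection. So the second fundamental form
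\[T_U\to\mathcal Hom(S,F^{n*}A/S)\]
is nonzero. Its kernel $\mathcal F$ is a foliation, since the connection has zero curvature and zero $p$-curvature. The target has $\mmax<0$ by Lemma \ref{lem:HN}. Hence $\deg\mathcal F>\deg T_U=0$, contrary to \eqref{eq:fol}.

(b) Otherwise the maximal destabilizing subsheaf $\mathcal F\subseteq T_U$ has positive degree. By (a) and Lemma \ref{lem:HN}, the maps $\mathcal F\otimes\mathcal F\to T_U/\mathcal F$ and $F^*\mathcal F\to T_U/\mathcal F$ given by the bracket and the $p$-th power vanish for reasons of slope. This again contradicts \eqref{eq:fol}.

(c) If $S\subseteq F_*A$, then $F^*S\subseteq F^*F_*A$. Where $A$ is locally free, the latter sheaf has a filtration whose factors embed in $A\otimes\Omega^{\otimes i}$ with $0\leq i\leq d(p-1)$ (\cite[Thm.~3.7]{Sun}). The first inequality follows from (a), (b) and Lemma \ref{lem:HN}. The second follows from an embedding $\Omega\subseteq\OO(aH)^b$.

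(d) If $r$ is the rank, then $\deg E_n$ and $r!\,\mmax(E_n)$ lie in $\bigcap_mp^m\Gamma=0$ by (a).
\end{proof}

\section{Semistable models and their heights}\label{sec:models}

In this section we assume \eqref{eq:hyp}. Let $k'\supseteq k$ be algebraically closed, let $T$ be a smooth projective curve over $k'$, and put $K=k'(T)$. We write $\pr:U\times_kT\to U_{k'}$ for the projection. The Frobenius twists of $X_{k'}$ are isomorphic to $X_{k'}$ as schemes, and we use this to transport $\deg$ and $H$ to them.

\begin{Definition}
Let $A$ be a vector bundle of degree $0$ on $U_K$. A \emph{model} of $A$ is a torsion-free coherent sheaf $\Lambda$ on $U\times T$ with generic fiber $A$. It is \emph{semistable} if all closed fibers $\Lambda_t$ are torsion-free and semistable. Its \emph{height} is
\[h(\Lambda)=-\deg\pr_*\Lambda+\deg R^1\pr_*\Lambda\in\Gamma.\]
\end{Definition}

The height is additive in exact sequences. Since $\deg\Lambda_t=0$, it does not change when $\Lambda$ is twisted by a line bundle from $T$.

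\begin{Lemma}\label{lem:height}
Let $A$ be a vector bundle of degree $0$ on $U_K$.
\begin{enumerate}
\item If $\Lambda$ is a model and $t\in T(k')$, then some iterated extension of copies of $\Lambda_t$ contains a subsheaf $N$ of degree $-h(\Lambda)$ which admits a surjection $N_K\to A$.
\item If $\Lambda$ is a semistable model and $\Lambda'$ is any model, then $0\leq h(\Lambda)\leq h(\Lambda')$.
\item If $A$ is a quotient of $C_K$, where $C$ is a semistable sheaf of degree $0$ on $U$, then $A$ has a model of height at most $0$.
\item If $A$ admits the structure of a $\DD_{U_K/K}$-module, every semistable model has height $0$.
\end{enumerate}
\end{Lemma}
\begin{proof}
Let $L$ be a line bundle of large degree on $T$, so that $R^1\pr_*(\Lambda\otimes L)=0$ and $\Lambda\otimes L$ is generated by $N:=\pr_*(\Lambda\otimes L)$. For $j\gg0$ the torsion-free sheaf $\pr_*(\Lambda\otimes L(-jt))$ vanishes generically, so it is zero. Hence $N$ embeds in $\pr_*(\Lambda\otimes L|_{jt})$. This proves (a), and it shows that $h(\Lambda)\geq0$ if $\Lambda$ is semistable.

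For the other inequality in (b), twist $\Lambda'$ so that $\Lambda'\subseteq\Lambda$. Then $\Lambda/\Lambda'$ is filtered by quotients of fibers $\Lambda_t$. These have nonnegative degrees, and the sum of the degrees is $h(\Lambda')-h(\Lambda)$.

For (c), let $\Lambda$ be the image of $C\boxtimes\OO_T$ in $A$. If $\deg L$ is large, $N$ is a quotient of $C\otimes H^0(T,L)$, so $\deg N\geq0$.

For (d), let $\Lambda$ be a semistable model, and let $\phi:U\times T\to U^{(n)}\times T$ be the $n$-th Frobenius relative to $T$. By Cartier descent $A=\phi^*A_n$, for a bundle $A_n\subseteq\phi_*A$ of degree $0$ on $U^{(n)}_K$. Then $\Lambda_n:=A_n\cap\phi_*\Lambda$ is a model of $A_n$. As $\phi_*\Lambda/\Lambda_n$ is flat over $T$, the fibers of $\Lambda_n$ embed in the sheaves $F^n_*\Lambda_t$. So $\Lambda_n$ is semistable by Proposition \ref{prop:ss}(c), and $\phi^*\Lambda_n$ is a semistable model of $A$ by Proposition \ref{prop:ss}(a). By (b) and flat base change,
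\[h(\Lambda)=h(\phi^*\Lambda_n)=p^nh(\Lambda_n)\in p^n\Gamma.\]
This holds for all $n$, and $\Gamma$ is finitely generated and torsion-free.
\end{proof}

We next construct semistable models locally on $T$. If $A$ is a torsion-free sheaf on $X_{k'((s))}$, a \emph{lattice} in $A$ is a coherent sheaf $\Lambda$ on $X_{k'[[s]]}$, flat over $k'[[s]]$, with generic fiber $A$ and with torsion-free special fiber $\overline\Lambda$. If $A'\subseteq A$, then $\Lambda\cap A'$ is a lattice in $A'$ whose special fiber embeds in $\overline\Lambda$. In particular $\mmax(A)\leq\mmax(\overline\Lambda)$.

\begin{Proposition}\label{prop:lattice}
Let $A$ be a vector bundle of rank $r$ and degree $0$ on $X_{k'((s))}$. Assume that all $F^{j*}A$, $j\geq 0$, are $H$-semistable with the Hilbert polynomial of $\OO_X^r$. Then, after enlarging $k'$, there is a lattice in $A$ with semistable special fiber.
\end{Proposition}
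\begin{proof}
Let $\phi_j:X^{(-j)}_{k'[[s]]}\to X_{k'[[s]]}$ be the $j$-th relative Frobenius. By Langton's theorem for the polarization $H$ (\cite[Thm.~2.B.1]{HL}), $\phi_j^*A$ has a lattice $\Lambda'_j$ with $H$-semistable special fiber. These special fibers form a bounded family. Put $\Lambda_j=A\cap\phi_{j*}\Lambda'_j$. Then $\overline\Lambda_j\subseteq F^j_*\overline{\Lambda'_j}$, and Proposition \ref{prop:ss}(c) shows that
\begin{equation}\label{eq:almost}
\mmax^H(\overline\Lambda_j)\text{ is bounded}\quad\text{and}\quad\mmax(\overline\Lambda_j)\to0.
\end{equation}
We now prove the conclusion, by induction on the rank, for every torsion-free sheaf $A$ of degree $0$ which has lattices satisfying \eqref{eq:almost}. Such a sheaf is semistable.

The $\overline\Lambda_j$ have the Hilbert polynomial of $A$, so they form a bounded family. Hence the $\Lambda_j$ are given by $k'[[s]]$-points of one Quot scheme $\mathcal Q$. Let $k''$ be an ultrapower of $k'$. The ultrapower of $k'[[s]]$ maps to $k''[[s]]$, so we obtain a $k''[[s]]$-point of $\mathcal Q$, that is, a flat sheaf $\Lambda_\infty$ on $X_{k''[[s]]}$. Its special fiber $[\overline\Lambda_j]$ is torsion-free. It is also semistable, since a subsheaf of positive degree would specialize to a subsheaf of the same degree in most $\overline\Lambda_j$. Let $A_\infty$ be the generic fiber of $\Lambda_\infty$.

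The locus in $\mathcal Q\times\Spec k'[[s]]$ where the fiber of $\Lambda_0$ has a nonzero map to the fiber of the universal sheaf is closed. It contains the generic point of each section $\Lambda_j$, hence the whole section, and hence the section $\Lambda_\infty$. So, replacing $k'$ by $k''$, we have a nonzero map $A\to A_\infty$.

Its image $Q$ and its kernel $A'$ have degree $0$, because $A$ and $A_\infty$ are semistable of degree $0$. The lattice $\Lambda_Q=\Lambda_\infty\cap Q$ has semistable special fiber. If $A'\neq0$, the lattices $\Lambda_j\cap A'$ satisfy \eqref{eq:almost}, so by induction $A'$ has a lattice $\Lambda_{A'}$ with semistable special fiber. Choose a coherent subsheaf of $A$ on $X_{k'[[s]]}$ with image $\Lambda_Q$, and add $s^{-a}\Lambda_{A'}$ to it for $a\gg0$. The result is an extension of $\Lambda_Q$ by $s^{-a}\Lambda_{A'}$, and is the required lattice.
\end{proof}

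\section{A rigidity statement for semisimple monodromy}\label{sec:rigid}

\begin{Proposition}\label{prop:rigid}
Assume \eqref{eq:hyp}. Let $E$ be a stratified bundle on $X$ whose monodromy group $G$ is connected and semisimple, and let $V$ be a nontrivial irreducible representation of $G$. Then there are a nontrivial composition factor $W$ of $\End(V)$ and a semistable bundle $P$ of degree $0$ on $U$ with the following property. For infinitely many $n$, the bundle $E(W)_n|_U$ is a quotient of a subsheaf of degree $0$ of an iterated extension of copies of $P$.
\end{Proposition}
\begin{proof}
Let $W_1,\dots,W_l$ be the nontrivial composition factors of $\End(V)$. We have $l\geq1$, since $\dim V>1$ and $G$ has no nontrivial unipotent quotient. Put $\mathfrak p=\End(V)/k$. Schur's lemma and $H^1(G,k)=\Hom(G,\mathbb G_a)=0$ give $\mathfrak p^G=0$.

\smallskip
\emph{Step 1: a generic limit of the $E_n$.}
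Let $M_i$ be the moduli space of $H$-stable vector bundles with the Hilbert polynomial of $\OO_X\otimes W_i$ (\cite[Thm.~4.1]{Lan04b}), and let $M=\prod M_i$. Pullback of families along the absolute Frobenius defines a $k$-morphism $\Phi$ from an open subset of $M_i$ to $M_i$, and likewise for $M$. For $n\gg0$ the bundles $E(W_i)_n$ define a point $x_n\in M(k)$, and $\Phi(x_{n+1})=x_n$.

The closure of $\{x_n\mid n\geq n_0\}$ is independent of $n_0\gg0$. So $\Phi$ is a dominant rational self-map of this closure, and it permutes the irreducible components, as in \cite[Lem.~3.7, 3.8]{EM}. Choose a component $B$ and $a>0$ such that $\Phi^a:B\dashrightarrow B$ is dominant. Choose a nonprincipal ultrafilter such that every dense open subset of $B$ contains $x_n$ for most $n$.

For a representation $V'$ of $G$ and $j\in\mathbb Z$, put $\EE(V')_j=[E(V')_{n+j}]$, in the notation of Remark \ref{rem:ultra}. This is an exact tensor functor to stratified bundles on $X_{k^*}$. Put $A_i=\EE(W_i)_0$. All Frobenius pullbacks $\EE(W_i)_{-j}$ of $A_i$ define points of $M_i$. The moduli point of $A_i$ is the generic point of the closure $B_i$ of the image of $B$ in $M_i$, and $\Phi^a:B_i\dashrightarrow B_i$ is dominant.

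\begin{Claim}
The bundle attached to the generic point of $B_i$ is semistable, and so are the bundles attached to all but finitely many points of codimension one.
\end{Claim}

For a point $b$ of the scheme $B_i$, let $u(b)\geq0$ be the maximal slope of the corresponding bundle. The function $u$ is bounded, and it takes values in $\frac1{r!}\Gamma$, where $r=\dim W_i$. Let $B_i^\circ\subseteq B_i$ be a dense open subset on which $\Phi^a$ is defined and quasi-finite. By Proposition \ref{prop:ss}(a), $u(\Phi^a b)=p^au(b)$ for $b\in B_i^\circ$. So $u$ vanishes at the generic point.

Now let $b$ have codimension one, with $u(b)>0$. As $u$ is bounded, the orbit of $b$ leaves $B_i^\circ$. Thus $\Phi^{aj}(b)=w$ for some $j\geq0$, where $w$ is one of the finitely many points of codimension one outside $B_i^\circ$, and $u(w)=p^{aj}u(b)\neq0$. As $\Gamma$ is finitely generated, this bounds $j$. For given $w$ and $j$ there are finitely many $b$. This proves the Claim.

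\smallskip
\emph{Step 2: an alternative.}
We show that one of the following holds over some finitely generated field $K_0$ with $k\subsetneq K_0\subseteq k^*$, over which all $A_i$ are defined.
\begin{enumerate}[label={(\Roman*)}]
\item There are a semistable bundle $C$ of degree $0$ on $U$ and a quotient $Q$ of $C_{K_0}$, such that $Q$ has a filtration whose factors are among $\OO$ and the $A_i$, and are not all equal to $\OO$.
\item $A_1$ is a $\DD_{U_{K_0}/K_0}$-module.
\end{enumerate}

Suppose first that $\EE(\mathfrak p)_0\otimes S^m\Omega$ has a nonzero section on $U_{k^*}$ for some $m>0$. View it as a map $(S^m\Omega)^\vee\to\EE(\mathfrak p)_0$, and let $Q$ be the $\DD$-submodule generated by its image. For $e\gg0$, $Q$ is a quotient of the base change of
\[C=\DD_{U/k}^{\leq e}\otimes_{\OO_U}(S^m\Omega)^\vee.\]
This bundle is filtered by the $(S^j\Omega\otimes S^m\Omega)^\vee$, so it is semistable of degree $0$ by Proposition \ref{prop:ss} and Lemma \ref{lem:HN}. The $A_i$ are $H$-stable, and $\DD$-submodules have $H$-degree zero, so the $A_i$ are simple $\DD$-modules. Therefore the composition factors of $Q$ are among $\OO$ and the $A_i$. They are not all trivial, since $H^0(\EE(\mathfrak p)_0)=0$ by Proposition \ref{prop:facts}(b). So (I) holds.

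Suppose now that there is no such section for any $m>0$. Consider the Azumaya algebra $\mathcal A=\EE(\End V)_0$, whose sheaf of $\OO$-linear derivations is $\EE(\mathfrak p)_0$. Choose $K_0$ so that $\mathcal A$ is defined over $K_0$, together with two $\DD$-stable subbundles whose quotient is $A_1$. The $\DD$-module structure of $\mathcal A$ is a compatible system of algebra isomorphisms $\tau_m$ between the two pullbacks of $\mathcal A$ to the $m$-th infinitesimal neighborhood of the diagonal of $U_{k^*}$, with $\tau_0$ the identity.

Assume that $\tau_{m-1}$ is defined over $K_0$. Its local liftings form a torsor on $U_{K_0}$ under the tensor product of the sheaf of derivations with $S^m\Omega$. Over $k^*$ this torsor has exactly one global section, namely $\tau_m$. Coherent cohomology commutes with field extensions, so the torsor is trivial over $K_0$, and $\tau_m$ is defined over $K_0$. By induction the whole $\DD$-module structure is defined over $K_0$, and (II) holds.

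\smallskip
\emph{Step 3: semistable models over a curve.}
Choose an affine $k$-variety $Z$ with function field $K_0$, such that each $A_i$ spreads out to a family $\mathcal E_i$ of $H$-stable bundles on $X\times Z$ and the classifying maps $Z\to B_i$ are flat. Let $z_n\in Z(k)$ be the points of Remark \ref{rem:ultra}. For most $n$, the fiber of $\mathcal E_i$ at $z_n$ is $E(W_i)_n$. Fix one such point and call it $z$. The fibers $P_i=\mathcal E_i|_z$ are semistable of degree $0$ by Proposition \ref{prop:ss}(d).

Choose a finite surjection $Z\to\mathbb A^{e}$ which sends $z$ to $0$. Let $k'$ be an algebraic closure of $k(\mathbb P^{e-1})$, and consider the generic line through $0$, defined over $k'$. Every component of its preimage in $Z_{k'}$ is a curve. Let $T$ be the smooth projective model of a component through $z$, and let $t_0\in T(k')$ lie over $z$. Then $K=k'(T)$ contains $K_0$. All but finitely many closed points of $T$ map to points of codimension at most one in $Z$, and hence, by flatness, in $B_i$.

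By the Claim, the pullback of $\mathcal E_i$ has semistable fibers over a dense open subset of $T$ which contains $t_0$. Extend it arbitrarily to a model. At each of the finitely many remaining points, modify this model by the lattice of Proposition \ref{prop:lattice}; this is possible because any two extensions over the completed local ring are commensurable. Enlarging $k'$ does no harm, as the fibers at new closed points are base changes of the generic fiber. We obtain semistable models $\Lambda_i$ of $(A_i)_K$ with $(\Lambda_i)_{t_0}=(P_i)_{k'}$.

\smallskip
\emph{Step 4: one of the heights vanishes.}
In case (II), $h(\Lambda_1)=0$ by Lemma \ref{lem:height}(d). In case (I), $Q_K$ has a model of height at most $0$ by Lemma \ref{lem:height}(c). It induces models of the factors of the filtration. Each factor has a semistable model, so these induced models have nonnegative heights by Lemma \ref{lem:height}(b). By additivity they all have height $0$. Using Lemma \ref{lem:height}(b) again, we get $h(\Lambda_i)=0$ for some $i$.

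Fix $i$ with $h(\Lambda_i)=0$. By Lemma \ref{lem:height}(a) at $t_0$, the bundle $(A_i)_K$ is a quotient of a subsheaf of degree $0$ of an iterated extension of copies of $(P_i)_K$. This configuration spreads out over a $k$-variety which dominates $Z$. So the same statement holds for the fibers of $\mathcal E_i$ at all $k$-points of a dense open subset of $Z$, and in particular at $z_n$ for most $n$. Take $W=W_i$ and $P=P_i$.
\end{proof}

\section{The canonical divisor of a variety with big monodromy}\label{sec:main}

Given a degree function, call an effective divisor \emph{null} if it has degree $0$. Call a rational function, or a rational section of a vector bundle, \emph{null} if its polar divisor is null. The null functions form a subfield of $k(X)$, because principal divisors have degree $0$. Its transcendence degree is less than $d$: the sum of the polar divisors of $d$ algebraically independent functions is big, and big divisors have positive degree.

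\begin{Lemma}\label{lem:descent}
Assume \eqref{eq:hyp}, and let $X\dashrightarrow Y$ be a dominant rational map such that all null functions are algebraic over $k(Y)$. Let $E$ and $W$ be as in Proposition \ref{prop:rigid}. Then $E(W)$ has finite monodromy on the normalization of every curve which passes through a very general point of $X$ and is contracted to a point of $Y$.
\end{Lemma}
\begin{proof}
Let $\mathcal T$ be the category whose objects are the semistable sheaves of degree $0$ on $U$, and whose morphisms are the linear maps of generic fibers which are regular along all prime divisors of positive degree. Such a morphism is a map of sheaves $A(-D)\to A'$ with $D$ null. Its kernel and image have degree $0$, and its image is saturated along all prime divisors of positive degree. Hence $\mathcal T$ is abelian and its objects have finite length. By Proposition \ref{prop:ss}(a), $F^*$ is an exact faithful endofunctor of $\mathcal T$.

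By Proposition \ref{prop:rigid}, infinitely many $E(W)_n$ have all of their composition factors among those of $P$. So infinitely many have the same class $J$ in the Grothendieck group of $\mathcal T$. Comparing two of them, we see that a power of $F^*$ fixes $J$. It preserves the length of $J$, so it permutes the simple constituents of $J$. Thus there is $c>0$ such that $F^{c*}S\cong S$ in $\mathcal T$ for all of these constituents $S$.

By Lang's theorem, there is a finite Galois extension of $k(X)$ over which the generic fiber of each $S$ has a basis fixed by this isomorphism. The fixed vectors are regular wherever the isomorphism and its inverse are regular, since there they form a finite \'etale scheme. Let $\psi:X'\to X$ be the normalization in this extension, with the degree function $\deg\circ\,\psi_*$, and put $E'=\psi^*E(W)$. A bundle of class $J$ has one of the $S$ as a subobject. So infinitely many $E'_n$ have a nonzero null section.

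Let $L\subseteq k(X')$ be the field of null functions, and let $N_n$ be the $L$-vector space of null sections of $E'_n$. The bundle $E'_n$ is semistable of degree $0$, by Galois descent of the Harder--Narasimhan filtration. Hence null sections which are linearly independent over $k(X')$ span a subbundle along every prime divisor of positive degree. Any null section in their span therefore has coefficients in $L$. This shows that $N_n\otimes_Lk(X')$ embeds in the generic fiber of $E'_n$.

Frobenius pullback maps $N_{n+1}$ into $N_n$. So $\dim_LN_n$ is nonincreasing and positive, and it is constant for $n\gg0$. The spans of the $N_n$ then define a nonzero stratified subbundle of $E'$ on the smooth locus of $X'$. As $G$ is connected, $E'$ is simple there by Proposition \ref{prop:facts}(a). Hence every $E'_n$ has a rational frame $e_n$ of null sections, and
\[F^*e_{n+1}=e_ng_n\quad\text{with }g_n\in\GL_{\dim W}(L).\]

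The field $L$ is algebraic over $k(Y)$, since the symmetric functions in the conjugates of a null function are null. Let $x\in X'(k)$ be very general. Then all $e_n$ are bases at $x$, and the entries of all $g_n$ are integral over the local ring of $Y$ at the image of $x$. On a curve through $x$ which is contracted in $Y$, the $g_n$ are therefore constant. So $E'$ is trivial on a dense open subset of this curve, and Proposition \ref{prop:facts}(a) completes the proof.
\end{proof}

\begin{Theorem}\label{thm:fibration}
Let $X$ be a normal projective $k$-variety which is not uniruled, and assume that $K_X$ is not big. Then there is a dominant rational map $X\dashrightarrow Y$ with $\dim Y<\dim X$ and with the following property. Let $k'\supseteq k$ be algebraically closed, and let $E$ be a stratified bundle on $X_{k'}$ with semisimple monodromy. Then $E$ has finite monodromy on the normalization of every curve which passes through a very general point of $X_{k'}$ and is contracted to a point of $Y_{k'}$.
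\end{Theorem}
\begin{proof}
By Lemma \ref{lem:HB} and Proposition \ref{prop:psef}, there is a degree function which satisfies \eqref{eq:hyp}. Let $k(Y)$ be its field of null functions.

A null function $f$ on $X_{k'}$ is algebraic over $k'(Y)$. Indeed, spread $f$ out to $X\times Z$ for a $k$-variety $Z$. Its restriction to $X\times\{z\}$ is null for general $z\in Z(k)$, and so lies in $k(Y)$. Hence the image of $X\times Z\dashrightarrow Y\times Z\times\mathbb A^1$ has the same dimension as $Y\times Z$. We only use this property of $Y$, so we may assume $k'=k$. This property and \eqref{eq:hyp} also pass to finite \'etale covers. So we may assume that the monodromy group $G$ is connected.

Let $G_1,\dots,G_m$ be the simple factors of the adjoint group of $G$. Apply Proposition \ref{prop:rigid} to a nontrivial irreducible representation of $G_j$. By Lemma \ref{lem:descent}, we obtain a nontrivial representation $W_j$ of $G_j$ such that $E(W_j)$ has finite monodromy on the curves in question. The map $G\to\prod_j\GL(W_j)$ has finite kernel, so $E$ has finite monodromy on them as well.
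\end{proof}

\begin{Corollary}\label{cor:strat}
If a normal projective $k$-variety $X$ carries a big stratified bundle with semisimple monodromy, then $K_X$ is big.
\end{Corollary}
\begin{proof}
Stratified bundles on $\mathbb P^1$ are trivial (\cite[Thm.~2.2]{Gie}), so $X$ is not uniruled. If $K_X$ were not big, Theorem \ref{thm:fibration} would give a curve with finite monodromy through a very general point.
\end{proof}

\begin{Corollary}\label{cor:rep}
Let $X$ be a normal projective $k$-variety, and let $q$ be a power of $p$. If there is a big continuous representation $\rho:\pi_1^{\text{\rm\'et}}(X)\to\GL_r(\mathbb F_q((t)))$ with semisimple monodromy, then $K_X$ is big.
\end{Corollary}
\begin{proof}
Take the base point in $U(k)$, and choose a $\rho$-stable $\mathbb F_q[[t]]$-lattice. Its reductions modulo $t^n$ are \'etale sheaves on $X$ and on its Frobenius twists. Tensoring them over $\mathbb F_q$ with the structure sheaves and applying Grothendieck's existence theorem gives a vector bundle on $X_{k[[t]]}$, together with descents along all relative Frobenius maps. Let $k'$ be an algebraic closure of $k((t))$, and let $E_\rho$ be the resulting stratified bundle on $X_{k'}$. The assignment $\rho\mapsto E_\rho$ is a tensor functor and is compatible with pullback.

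We claim that the monodromy group $G$ of $E_\rho$ is the Zariski closure of the image of $\rho$ in $\GL_r(k')$. By functoriality $G$ is contained in this closure. By Chevalley's theorem, it remains to show that a $G$-stable line in a representation of $\GL_r$ defined over $\mathbb F_p$ is stable under $\rho$. Let $\sigma$ be the composite of $\rho$ with this representation. The line defines a $\DD$-stable subbundle of $E_\sigma|_U$, defined over a finite extension $k((s))$ of $k((t))$. Saturate it over $k[[s]]$ and reduce modulo $s^n$. The result is a stratified subbundle of the stratified bundle on $U$ attached to the representation $\sigma\otimes k[[s]]/s^n$, which has finite image. So its fiber is stable under the fundamental group. Letting $n$ grow proves the claim.

As $\mathbb P^1$ is simply connected, $X$ is not uniruled. If $K_X$ were not big, we could apply Theorem \ref{thm:fibration} to $E_\rho$. A very general point of $X_{k'}$ can be chosen in $X(k)$, and a contracted curve through it can be chosen over $k$. By the claim, applied to the normalization of this curve, $\rho$ has finite image on it. This contradicts the bigness of $\rho$.
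\end{proof}

\begin{Corollary}\label{cor:sub}
In the situation of Corollary \ref{cor:strat} or \ref{cor:rep}, there is a countable union $\Sigma$ of proper closed subsets of $X$ with the following property. If $X'$ is a normal projective variety of positive dimension, and $X'\to X$ is generically finite onto its image and does not map into $\Sigma$, then $K_{X'}$ is big.
\end{Corollary}
\begin{proof}
If $X'\to X$ is dominant, the pullback is big and its monodromy group has finite index, so the previous corollaries apply.

In general, let $k_0\subseteq k$ be a countable algebraically closed field of definition of $X$, and let $\Sigma$ be the union of all proper closed subsets defined over $k_0$. Spread $X'\to X$ out to a flat projective family $\mathcal X\to Z$ with normal geometric fibers, over a smooth affine $k_0$-variety $Z$. Then $\mathcal X\to X$ is dominant, and we may assume that it is generically finite on each fiber. Cutting $Z_k$ by very general hyperplanes, we find a smooth subvariety $Z'\subseteq Z_k$ such that $\mathcal X|_{Z'}\to X$ is dominant and generically finite.

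By the first case, a normal projective compactification of $\mathcal X|_{Z'}$ over $X$ has big canonical divisor. Hence so has the fiber over a very general point of $Z'$. This point lies over the generic point of $Z$, so the fiber is isomorphic to $X'$ up to an automorphism of $k$.
\end{proof}

\begin{Remark}\label{rem:sharp}
A line bundle of degree zero and infinite order on an elliptic curve underlies a big stratified bundle with monodromy group $\mathbb G_m$. So ``semisimple'' cannot be weakened to ``reductive''. Pulling back from $X$ to $X\times\mathbb P^1$ shows that bigness is needed as well.

We do not know whether $\Sigma$ can be taken to be Zariski closed, or whether the Main Theorem has a logarithmic version for regular singular stratified bundles. The proof does not apply to $\ell$-adic representations, because it relies on the algebraic family of Section \ref{sec:rigid}.
\end{Remark}

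\begin{thebibliography}{Lan04b}
\bibitem[BPZ26]{BPZ} J.~Baudin, Z.~Patakfalvi and Y.~Zhang, \emph{Hyperbolicity of moduli spaces of $K$-trivial varieties in positive characteristic}, arXiv:2612.50888.
\bibitem[BLR90]{BLR} S.~Bosch, W.~L\"utkebohmert and M.~Raynaud, \emph{N\'eron models}, Springer, 1990.
\bibitem[CCE15]{CCE} F.~Campana, B.~Claudon and P.~Eyssidieux, \emph{Repr\'esentations lin\'eaires des groupes k\"ahl\'eriens: factorisations et conjecture de Shafarevich lin\'eaire}, Compos. Math. \textbf{151} (2015).
\bibitem[Deb01]{Deb} O.~Debarre, \emph{Higher-dimensional algebraic geometry}, Springer, 2001.
\bibitem[Den25]{Deng} Y.~Deng, \emph{Topology, hyperbolicity, and the Shafarevich conjecture for complex algebraic varieties}, arXiv:2512.24458.
\bibitem[dS07]{dS} J.~P. dos Santos, \emph{Fundamental group schemes for stratified sheaves}, J. Algebra \textbf{317} (2007).
\bibitem[Eke87]{Eke} T.~Ekedahl, \emph{Foliations and inseparable morphisms}, Algebraic geometry, Bowdoin 1985, Proc. Sympos. Pure Math. \textbf{46} (1987).
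\bibitem[EM10]{EM} H.~Esnault and V.~Mehta, \emph{Simply connected projective manifolds in characteristic $p>0$ have no nontrivial stratified bundles}, Invent. Math. \textbf{181} (2010).
\bibitem[FL17]{FL} M.~Fulger and B.~Lehmann, \emph{Zariski decompositions of numerical cycle classes}, J. Algebraic Geom. \textbf{26} (2017).
\bibitem[Gie75]{Gie} D.~Gieseker, \emph{Flat vector bundles and the fundamental group in non-zero characteristics}, Ann. Scuola Norm. Sup. Pisa (4) \textbf{2} (1975).
\bibitem[GKP16]{GKP} D.~Greb, S.~Kebekus and T.~Peternell, \emph{Movable curves and semistable sheaves}, Int. Math. Res. Not. (2016).
\bibitem[HL10]{HL} D.~Huybrechts and M.~Lehn, \emph{The geometry of moduli spaces of sheaves}, 2nd ed., Cambridge University Press, 2010.
\bibitem[JLR26]{JLR} E.~Jovinelly, B.~Lehmann and E.~Riedl, \emph{Slope stability for normal varieties}, arXiv:2611.24732.
\bibitem[Kol96]{Kol} J.~Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.
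\bibitem[LN59]{LN} S.~Lang and A.~N\'eron, \emph{Rational points of abelian varieties over function fields}, Amer. J. Math. \textbf{81} (1959).
\bibitem[Lan04a]{Lan04a} A.~Langer, \emph{Semistable sheaves in positive characteristic}, Ann. of Math. \textbf{159} (2004).
\bibitem[Lan04b]{Lan04b} A.~Langer, \emph{Moduli spaces of sheaves in mixed characteristic}, Duke Math. J. \textbf{124} (2004).
\bibitem[Lan15]{Lan15} A.~Langer, \emph{Generic positivity and foliations in positive characteristic}, Adv. Math. \textbf{277} (2015).
\bibitem[LZ25]{LZ} A.~Langer and L.~Zhang, \emph{$F$-divided bundles on normal $F$-finite schemes}, arXiv:2510.10582.
\bibitem[Mok92]{Mok} N.~Mok, \emph{Factorization of semisimple discrete representations of K\"ahler groups}, Invent. Math. \textbf{110} (1992).
\bibitem[RR84]{RR} S.~Ramanan and A.~Ramanathan, \emph{Some remarks on the instability flag}, T\^ohoku Math. J. \textbf{36} (1984).
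\bibitem[Sun08]{Sun} X.~Sun, \emph{Direct images of bundles under Frobenius morphism}, Invent. Math. \textbf{173} (2008).
\bibitem[Zuo96]{Zuo} K.~Zuo, \emph{Kodaira dimension and Chern hyperbolicity of the Shafarevich maps for representations of $\pi_1$ of compact K\"ahler manifolds}, J. Reine Angew. Math. \textbf{472} (1996).
\end{thebibliography}
\end{document}
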